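\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\esup}{\operatorname*{ess\,sup}}
\newcommand{\einf}{\operatorname*{ess\,inf}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\title{Partial Regularity in Time of Weak Solutions to the 3D Compressible Navier--Stokes System with Large Data and Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
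\maketitle

\begin{abstract}
We prove a compressible counterpart of the structure theorem of Leray and Scheffer. Consider the barotropic Navier--Stokes system on the three-dimensional torus, with constant viscosities and pressure $\rho^\gamma$, $\gamma>3$. Outside a closed set of times of zero $\frac{\gamma+3}{2\gamma}$-dimensional Hausdorff measure, every finite energy weak solution has locally bounded density and $H^1$ velocity. Between singular times the energy equality holds and a positive lower bound of the density persists. No smallness or symmetry is assumed, and the initial density may vanish or be unbounded. The proof has two parts. An iteration passing from the Euler scaling to the viscous one shows that small dissipation forces the pressure into $L^2$. A comparison with a linear Galerkin problem then shows that a weak solution with $H^1$ velocity and $L^2$ pressure immediately acquires a bounded density.
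\end{abstract}

\section{Introduction and main results}

A viscous barotropic fluid in $\T^3=\mathbb R^3/\mathbb Z^3$ is governed by
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P=\cL u\triangleq\mu\Delta u+(\mu+\lambda)\nabla\dv u,
\end{cases}
\end{equation}
where $\rho\ge0$ is the density, $u$ the velocity and $P=\rho^\gamma$ the pressure. The viscosities are constants, and we assume
\begin{equation}\label{par}
\mu>0,\qquad \nu\triangleq2\mu+\lambda>0,\qquad \gamma>3 .
\end{equation}

Global regular solutions of \eqref{ns} are known under smallness assumptions, by the work of Matsumura--Nishida \cite{MN}, Hoff \cite{Hoff} and Huang--Li--Xin \cite{HLX}. Desjardins \cite{Des} and Danchin--Mucha \cite{DM} constructed local solutions with merely bounded density and $H^1$ velocity. For arbitrary data of finite energy, Lions \cite{Lions} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP} obtained global weak solutions. Smooth solutions can implode for certain smaller values of $\gamma$; see \cite{MRRS,CGSS}.

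The regularity theory for large data has developed mainly in two dimensions, with a bulk viscosity $\lambda=\rho^\beta$. Vaigant--Kazhikhov \cite{VK} treated $\beta>3$. The range $\beta>4/3$ was reached by Huang--Li \cite{HL} on the torus and by Fan--Li--Li \cite{FLL} in bounded domains with slip conditions. Recently Fan--Jiang--Li--L\"u \cite{FJLL1,FJLL2} covered $\beta>1$, and Fan--Huang--Lei \cite{FHL} and Li--Liang--Ye \cite{LLY} covered $\beta=1$. All these works turn on an upper bound of the density, which they obtain from the growth of $\lambda$. That mechanism is absent for constant viscosities. In particular, \cite[Remark 1.2]{FLL} contrasts the solutions found there with the Lions--Feireisl solutions, for which even the persistence of a positive density was left open.

For incompressible flow, Leray \cite{Ler} and Scheffer \cite{Sch} showed that a weak solution satisfying the strong energy inequality is regular outside a closed set of times of zero $\frac12$-dimensional Hausdorff measure. Caffarelli--Kohn--Nirenberg \cite{CKN} later localized this in space. We know of no such theorem for \eqref{ns}. The weak-strong uniqueness principles in \cite{Ger,FJN} require a regular reference solution, and so cannot be restarted from the state of a weak solution at a typical time. The dimension estimate of Hu \cite{Hu} concerns a different object, the concentration set of approximate solutions. The purpose of this paper is to prove a structure theorem for \eqref{ns}.

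We write $\|\cdot\|_p$ for the $L^p$ norm in space, $\langle f\rangle$ for the mean of $f$, and $\Delta^{-1}f$ for the mean-free solution of $\Delta g=f-\langle f\rangle$. We set
\begin{gather*}
\dot f\triangleq f_t+u\cdot\nabla f,\qquad F\triangleq\nu\dv u-P,\qquad\omega\triangleq\curl u,\\
a(u,v)\triangleq\int(\mu\curl u\cdot\curl v+\nu\dv u\dv v)\,dx,\qquad
E(t)\triangleq\int\Big(\frac12\rho|u|^2+\frac{P}{\gamma-1}\Big)dx .
\end{gather*}
Note that $a(u,u)$ is equivalent to $\|\nabla u\|_2^2$. The central exponent is
\begin{equation}\label{alpha}
\alpha\triangleq\frac{\gamma+3}{2\gamma}\in\Big(\frac12,1\Big).
\end{equation}

\begin{definition}\label{def}
Let $0<T<\infty$. A distributional solution of \eqref{ns} in $(0,T)\times\T^3$ is a finite energy weak solution if $0\le\rho\not\equiv0$, $E\in L^\infty(0,T)$, $u\in L^2(0,T;H^1)$, and
\begin{equation}\label{en}
\frac{d}{dt}E+a(u,u)\le0\quad\text{in }\mathcal D'(0,T).
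\end{equation}
A time $t\in(0,T)$ is regular if $\rho\in L^\infty(I\times\T^3)$ and $u\in L^\infty(I;H^1)$ for some neighborhood $I$ of $t$. The set of the remaining, singular, times is denoted by $\cS$.
\end{definition}

This is the class of \cite{FNP}. By the theory of \cite{Lions,FNP}, it contains a solution for all data of finite energy and positive mass. We put $E_0\triangleq\esup E$ and $m_0\triangleq\int\rho\,dx$. Our main result is the following.

\begin{theorem}\label{th1}
Assume \eqref{par}, and let $(\rho,u)$ be any finite energy weak solution. Then $\cS$ is closed in $(0,T)$ and
\begin{equation}\label{haus}
\mathcal H^{\alpha}(\cS)=0 .
\end{equation}
More precisely, $t_0\in(0,T)$ is regular whenever
\begin{equation}\label{crit}
\lim_{\tau\to0}\tau^{-\alpha}\int_{t_0-\tau}^{t_0+\tau}\|\nabla u\|_2^2\,dt=0 .
\end{equation}
On each compact interval $I\subset(0,T)\setminus\cS$ we have
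\begin{equation}\label{reg}
\rho\in L^\infty(I\times\T^3),\quad u\in L^\infty(I;H^1)\cap L^2(I;W^{1,6}),\quad F,\omega\in L^2(I;H^1).
\end{equation}
Moreover, \eqref{en} is an equality in the interior of $I$, and there is a constant $C_I$ such that
\begin{equation}\label{low}
\einf\rho(t)\ge C_I^{-1}\einf\rho(s)\qquad\text{for } s<t\text{ in }I.
\end{equation}
\end{theorem}

The second result is a local regularity theorem for weak solutions. It also gives a lower bound of Leray's type near a singular time. Let
\[
\Phi_s\triangleq1+\|u(s)\|_{H^1}^2+\|P(s)\|_2^2\in[1,\infty].
\]

\begin{theorem}\label{th2}
Under the assumptions of Theorem \ref{th1}, there is $c_0>0$, depending only on $\mu,\nu,\gamma,E_0,m_0$, with the following property. For almost every $s$ with $\Phi_s<\infty$, all times $t\in(0,T)$ satisfying
\[
0<t-s<c_0\Phi_s^{-\frac{2\gamma}{\gamma-3}}
\]
are regular. Consequently, if $t_*\in\cS$, then $\Phi_s\ge\big(c_0/(t_*-s)\big)^{\frac{\gamma-3}{2\gamma}}$ for almost every $s<t_*$.
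\end{theorem}

\begin{remark}
The exponent $\alpha$ is dictated by scaling. System \eqref{ns} is invariant under
\[
(\rho,u)\mapsto\big(\epsilon^{\frac2{\gamma+1}}\rho,\ \epsilon^{\frac{\gamma-1}{\gamma+1}}u\big)\big(\epsilon^{\frac{2\gamma}{\gamma+1}}t,\ \epsilon x\big),
\]
and the quantity in \eqref{crit} is dimensionless for this scaling. We have $\alpha<1$ exactly when $\gamma>3$. As $\gamma\to\infty$, $\alpha$ tends to the incompressible value $\frac12$.
\end{remark}

\begin{remark}
Discontinuities of the density persist along the flow, so smoothness cannot be expected at regular times. The class \eqref{reg} is essentially that of \cite{Des}. We do not claim that $\cS$ is empty, and we prove nothing for $\gamma\le3$.
\end{remark}

\begin{remark}
By \eqref{low}, a Lions--Feireisl solution can lose a positive lower bound of its density only at a singular time. By reflection across the faces, the theorems also hold in the cube $(0,\frac12)^3$ with the slip conditions $u\cdot n=0$, $\omega\times n=0$. In particular they cover planar flows in a square with the boundary conditions of \cite{FLL}.
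\end{remark}

Let us explain the proof. Leray's argument uses that $u(s)\in H^1$ for almost every $s$, and that a weak solution is regular for a while after such a time. Both steps meet new obstacles here.

First, the quantity which controls the lifespan is $\Phi_s$, whereas the energy bounds $P$ only in $L^1$. The known space-time estimate \cite{Lions} gives $P\in L^{5/3-1/\gamma}$, which is short of $L^2$. The scaled potential energy need not be small on any scale at which we can start an iteration, since a compressed region can be held together by inertia. We therefore use a two-parameter scaling, with a pressure level $p$ and a time $\tau$, in which the viscosity becomes $(p\tau)^{-1}$. We prove a decay estimate which is uniform for $p\tau\ge1$. Because $\gamma>3$, it allows us to halve the Reynolds number $p\tau$ at each step until it equals $1$. From there an iteration in the spirit of \cite{CKN} yields $P\in L^2$ at suitable times.

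Second, at such a time the density may be unbounded and has no derivatives, so there is no strong solution to compare with. We compare $u$ instead with the solution $v$ of a linear Galerkin problem whose coefficients are the weak solution itself, with the density truncated at a level $K$. The number $n$ of modes must be small enough that $\dv v\ge0$ where the pressure is truncated, and large enough that the Galerkin error is negligible. These requirements read
\[
K^{\frac{\gamma+1}2}\ll n\ll K^{\frac{2\gamma}3},
\]
and they are compatible exactly when $\gamma>3$.

Several tools are borrowed. The pressure test function is a localized form of the one in \cite{Lions}, and the relative energy is a truncated form of that in \cite{Ger,FJN}. Subtracting $\cL^{-1}\nabla P$ from the velocity goes back to \cite{Hoff,Des,SWZ}. The final passage to a bounded density uses the quantity $\nu\log\rho+\Delta^{-1}\dv(\rho u)$ of \cite{VK,Lions,Des}, and the H\"older cancellation in its commutator as in \cite{HL,FLL}.

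Section \ref{s2} collects preliminary facts. Section \ref{s3} gives the $L^2$ bound of the pressure, and Section \ref{s4} the upper bound of the density. The theorems are proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

We start with the renormalization lemma of DiPerna and Lions.

\begin{lemma}[\cite{DL,Lions}]\label{lren}
Let $f\in L^2_{t,x}$ and $u\in L^2_tH^1$ satisfy $f_t+\dv(fu)=h\in L^1_{t,x}$. If $g\in C^1$ has bounded derivative, then
\[
g(f)_t+\dv(g(f)u)+(fg'(f)-g(f))\dv u=g'(f)h .
\]
\end{lemma}

This applies to $\rho$, since $\gamma>2$. It is also standard \cite{Lions,Fei} that $\rho\in C([0,T];L^p)$ for $p<\gamma$, that the momentum has a representative which is weakly continuous in $L^{2\gamma/(\gamma+1)}$, and that
\begin{equation}\label{poi}
\|f\|_{H^1}^2\le C(m_0,E_0,\gamma)\Big(\|\nabla f\|_2^2+\int\rho|f|^2dx\Big).
\end{equation}
We call a time $s$ \emph{admissible} if $u(s)\in H^1$, the momentum at time $s$ equals $\rho(s)u(s)$, and
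\[
E(t)+\int_s^ta(u,u)\,dt'\le E(s)\qquad\text{for almost every }t>s .
\]
By \eqref{en}, almost every time is admissible.

Next we truncate the pressure. Fix a smooth, concave, nondecreasing function $\mathcal T$ on $[0,\infty)$ with $\mathcal T(z)=z$ for $z\le1$ and $\mathcal T(z)=2$ for $z\ge3$. For $\Lambda>0$ let
\begin{equation}\label{trunc}
\hat P\triangleq\Lambda\mathcal T(P/\Lambda),\qquad H(\rho)\triangleq\rho\int_0^\rho\frac{(P-\hat P)(z)}{z^2}\,dz .
\end{equation}
Then $\min\{P,\Lambda\}\le\hat P\le\min\{P,2\Lambda\}$ and $|\rho\hat P'(\rho)|\le\gamma\hat P$. With $C_*\triangleq2^{\gamma+2}$, we also have
\begin{equation}\label{H}
C^{-1}P\one_{\{P\ge C_*\Lambda\}}\le H\le CP\one_{\{P>\Lambda\}},\qquad C=C(\gamma).
\end{equation}

Let $\mathcal V$ be the class of vector fields $v\in H^1_tL^2\cap L^\infty_tW^{1,6}$ with bounded divergence. Note that $\rho u\in L^2_{t,x}$ and $\rho|u|^2\in L^1_tL^{3/2}$. Mollifying in $x$, we see that each $v\in\mathcal V$ is a test function for the momentum equation; the term $P\dv v$ passes to the limit by dominated convergence. Likewise $|v|^2$ is a test function for the continuity equation.

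\begin{lemma}\label{lrel}
Let $s$ be admissible, $v\in\mathcal V$, $w=u-v$ and $\cE=\int(\frac12\rho|w|^2+H)dx$. Then, for almost every $t>s$,
\begin{equation}\label{rel}
\cE(t)+\int_s^ta(u,w)\,dt'\le\cE(s)+\int_s^t\!\!\int\big(\hat P\dv u-P\dv v-\rho\dot v\cdot w\big)dx\,dt'.
\end{equation}
\end{lemma}

\begin{proof}
The function $\hat H=\frac P{\gamma-1}-H$ has bounded derivative and satisfies $\rho\hat H'-\hat H=\hat P$. Lemma \ref{lren} gives $\frac d{dt}\int\hat H\,dx=-\int\hat P\dv u\,dx$. Furthermore,
\[
\frac d{dt}\int\rho u\cdot v\,dx=\int(\rho u\cdot\dot v+P\dv v)dx-a(u,v),\qquad
\frac d{dt}\int\frac{\rho|v|^2}2dx=\int\rho v\cdot\dot v\,dx .
\]
Combining these three identities with the energy inequality from time $s$ gives \eqref{rel}.
\end{proof}

Finally we describe the scaling. Given $p,\tau>0$ and a time $t$, put
\begin{equation}\label{units}
\ell\triangleq p^{\frac{\gamma-1}{2\gamma}}\tau,\qquad e\triangleq p\ell^3=(p\tau)^3p^{-\alpha},
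\end{equation}
and
\[
(\tilde\rho,\tilde u)(t',x)\triangleq\Big(p^{-1/\gamma}\rho,\ \frac\tau\ell u\Big)(t+\tau t',\ell x).
\]
This pair is a finite energy weak solution on the torus $\T_L$ of side $L=1/\ell$, with $\cL$ replaced by $\kappa\cL$, where $\kappa=(p\tau)^{-1}$. Its pressure is $\tilde P=P/p$. Let
\[
A\triangleq\|\nabla u\|_2+\|u\|_6,
\]
and let $\tilde A$ be the same quantity for $\tilde u$. A change of variables shows
\begin{gather}
\int\min\{\tilde P^2,\tilde P\}dx=\frac1e\int\min\Big\{\frac{P^2}p,P\Big\}dx,\label{sc1}\\
\int_{-1}^1\tilde A^2dt'=\frac{1}{(p\tau)^{2-\alpha}\tau^\alpha}\int_{t-\tau}^{t+\tau}A^2dt'.\label{sc2}
\end{gather}

\section{A priori estimates (I): $L^2$ bound of the pressure}\label{s3}

In this section the constants depend only on $\mu,\nu,\gamma$. The first lemma is stated in scaled variables. It is essential that it be uniform in $L$ and $\kappa$.

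\begin{lemma}\label{lunit}
Let $L\ge4$ and $0<\kappa\le1$. Let $(\rho,u)$ be a finite energy weak solution on $(-1,1)\times\T_L$, with $\cL$ replaced by $\kappa\cL$. Assume
\[
Y\triangleq\esup_{|t|<1}\int\min\{P^2,P\}dx\le1,\qquad D\triangleq\int_{-1}^1A^2dt\le1 .
\]
Then
\begin{gather}
\int_{-3/4}^{3/4}\int P\one_{\{P\ge1\}}dxdt\le C\int_{-1}^1\int\frac{(\dv u)^2}{P}\one_{\{P>1/2\}}dxdt+C(Y+D)^{4/3},\label{u1}\\
\esup_{|t|<1/2}\int P\one_{\{P\ge C_*\}}dx\le C\big(D+\sqrt{DY}+Y^{4/3}\big).\label{u2}
\end{gather}
\end{lemma}

\begin{proof}
Since $\gamma>3$, the definition of $Y$ gives
\begin{equation}\label{u3}
\|P\one_{\{P\le1\}}\|_2^2+\|P\one_{\{P>1\}}\|_1+\|\rho\one_{\{\rho>1\}}\|_3^3+|\{P>\tfrac12\}|\le CY .
\end{equation}
Splitting at $\rho=1$, we obtain for every vector field $f$
\begin{equation}\label{u4}
\Big|\int\rho u\cdot f\,dx\Big|\le CA\big(\|f\|_{6/5}+Y^{1/3}\|f\|_2\big).
\end{equation}

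\emph{Proof of \eqref{u1}.} Let $b=b(\rho)\in[0,1]$ be smooth, with $b=0$ where $P\le\frac12$ and $b=1$ where $P\ge1$. Let $\eta$ be a radial mollifier supported in the unit ball, and set
\[
\varphi\triangleq\nabla\Delta^{-1}(b-\eta*b)=\Gamma*b,\qquad\Gamma\triangleq\frac{x}{4\pi|x|^3}-\eta*\frac{x}{4\pi|x|^3}.
\]
By the mean value property, $\Gamma$ is supported in the unit ball, so $\Gamma\in L^1$. Young's inequality and the Calder\'on--Zygmund estimates, whose constants do not depend on $L$, give
\[
\|\varphi\|_r+\|\nabla\varphi\|_r\le C_rY^{1/r},\qquad1<r<\infty.
\]
By Lemma \ref{lren}, $b_t=-\dv(bu)+(b-\rho b')\dv u$. Both $b$ and $b-\rho b'$ are bounded and vanish outside a set of measure at most $CY$. Hence
\[
\|\varphi_t\|_{6/5}\le CAY^{1/3},\qquad\|\varphi_t\|_2\le CA .
\]
In particular $\varphi\in\mathcal V$.

Take $0\le\chi\in C_c^\infty(-1,1)$ with $\chi=1$ on $[-\frac34,\frac34]$, and test the momentum equation with $\chi\varphi$. Since $\varphi$ is a gradient,
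\begin{align*}
\iint\chi Pb={}&\iint\chi P\,\eta*b+\kappa\nu\iint\chi\dv u\,(b-\eta*b)\\
&-\iint\rho u\cdot\big(\chi'\varphi+\chi\varphi_t+\chi u\cdot\nabla\varphi\big).
\end{align*}
We have $\|\eta*b\|_2+\|\eta*b\|_\infty\le CY$. So the first term on the right is at most $CY^{3/2}$, by \eqref{u3}. The second is at most
\[
\frac12\iint\chi Pb+C\iint\frac{(\dv u)^2}Pb+CY\sqrt D .
\]
Finally, $\|u\cdot\nabla\varphi\|_{6/5}\le CAY^{2/3}$ and $\|u\cdot\nabla\varphi\|_2\le CAY^{1/3}$. Thus \eqref{u4} bounds the third term by $C(\sqrt DY^{5/6}+DY^{1/3})$. This proves \eqref{u1}.

\emph{Proof of \eqref{u2}.} By \eqref{u1} and Chebyshev's inequality, there is an admissible time $s\in(-\frac34,-\frac12)$ with
\[
A(s)^2\le CD,\qquad\int P(s)\one_{\{P(s)\ge1\}}dx\le C(D+Y^{4/3}).
\]
Apply Lemma \ref{lrel}, with $a$ replaced by $\kappa a$, to $\Lambda=1$ and the time-independent field $v=\eta*u(s)$. For $2\le r\le6$ and $2\le r'\le\infty$,
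\[
\|u(s)-v\|_r+\|\nabla v\|_{r'}\le C\sqrt D .
\]
Together with \eqref{H} and \eqref{u3}, this gives $\cE(s)\le C(D+Y^{4/3})$. The other terms in \eqref{rel} satisfy
\begin{gather*}
-\kappa a(u,w)\le\tfrac14a(v,v)\le CD,\qquad
\Big|\int(\hat P\dv u-P\dv v)dx\Big|\le C\sqrt Y\,(A+\sqrt D),\\
\Big|\int\rho(u\cdot\nabla v)\cdot w\,dx\Big|\le C\sqrt{\cE}\,\|u\|_6\big(\|\nabla v\|_3+Y^{1/6}\|\nabla v\|_6\big)\le C\sqrt{\cE D}\,A .
\end{gather*}
Therefore $\esup_{s<t<1}\cE\le C(D+\sqrt{DY}+Y^{4/3})$, and \eqref{u2} follows from \eqref{H}.
\end{proof}

We return to $\T^3$. Let $N\ge2$, and let $p_0,\tau_0$ satisfy $p_0\tau_0\ge1$ and $\ell_0\le\frac14$. Here and below $\ell_j,e_j$ are given by \eqref{units} with $(p,\tau)=(p_j,\tau_j)$. Define
\begin{equation}\label{seq}
p_{j+1}=Np_j,\qquad p_{j+1}\tau_{j+1}=\max\{\tfrac12p_j\tau_j,\,1\}.
\end{equation}
Then
\begin{equation}\label{seq2}
\tau_{j+1}\le\frac{\tau_j}N,\qquad\ell_{j+1}\le\ell_j,\qquad e_{j+1}\ge\frac{e_j}{8N^\alpha}.
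\end{equation}
For all large $j$ we have $p_j\tau_j=1$, and so $e_j=\tau_j^\alpha$. When $(t-\tau_j,t+\tau_j)\subset(0,T)$, set
\[
\cY_j(t)\triangleq\frac1{e_j}\esup_{|t'-t|<\tau_j}\int\min\Big\{\frac{P^2}{p_j},P\Big\}(t')\,dx,\qquad
\cA_j(t)\triangleq\tau_j^{-\alpha}\int_{t-\tau_j}^{t+\tau_j}A^2dt'.
\]

\begin{lemma}\label{lit}
Let $\zeta\triangleq\frac78(1-\alpha)$. There are $N\ge2$, $\delta\in(0,1)$ and $C_1\ge1$, depending only on $\mu,\nu,\gamma$, such that $\cY_j(t)\le\delta$ and $\cA_j(t)\le1$ imply
\begin{equation}\label{it}
\cY_{j+1}(t)\le\tfrac12N^{-\zeta}\cY_j(t)+C_1\cA_j(t).
\end{equation}
\end{lemma}

\begin{proof}
Since $p_j\tau_j\ge1$, formulas \eqref{sc1}--\eqref{sc2} show that Lemma \ref{lunit} applies to the solution scaled with $(p_j,\tau_j)$, with $Y=\cY_j$ and $D\le\cA_j$. Pointwise,
\[
\min\Big\{\frac{P^2}{Np_j},P\Big\}\le\frac{C_*}N\min\Big\{\frac{P^2}{p_j},P\Big\}+P\one_{\{P\ge C_*p_j\}}.
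\]
Take $\delta=N^{-3}$. Then \eqref{u2} and \eqref{seq2} give
\[
\cY_{j+1}\le8N^\alpha\Big[\frac{C_*}N\cY_j+C\big(\cA_j+\sqrt{\cA_j\cY_j}+\cY_j^{4/3}\big)\Big]\le CN^{\alpha-1}\cY_j+CN^{\alpha+1}\cA_j,
\]
with $C$ independent of $N$. Since $\zeta<1-\alpha$, \eqref{it} holds for large $N$.
\end{proof}

We can now prove the main estimate of this section.

\begin{proposition}\label{pgood}
Suppose that $t_0$ satisfies \eqref{crit}. Then there are $\sigma_i\to0$ and admissible times $s_i\in(t_0-\sigma_i,t_0)$ such that $\sigma_i^{1-\alpha}\Phi_{s_i}\to0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Decay at $t_0$.} By \eqref{poi} and $\alpha<1$, condition \eqref{crit} also holds with $A^2$ in place of $\|\nabla u\|_2^2$. Fix $e_0=\gamma E_0/\delta$, and for a given $p_0$ determine $\tau_0$ from \eqref{units}. As $p_0\to\infty$,
\[
\ell_0=(e_0/p_0)^{1/3}\to0,\qquad\tau_0\to0,\qquad p_0\tau_0=(e_0p_0^\alpha)^{1/3}\to\infty .
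\]
We may therefore fix $p_0$ so large that $\ell_0\le\frac14$, $p_0\tau_0\ge1$, $(t_0-\tau_0,t_0+\tau_0)\subset(0,T)$, and $\cA_j(t_0)\le\delta/(2C_1)$ for all $j$.

Since $\int P\,dx\le\gamma E_0$, we have $\cY_0(t_0)\le\delta$. By \eqref{it}, $\cY_j(t_0)\le\delta$ for all $j$. As $\cA_j(t_0)\to0$, it also follows from \eqref{it} that
\[
\varepsilon_j\triangleq\cY_j(t_0)+\cA_j(t_0)\to0 .
\]

\emph{Step 2. Geometric decay at most nearby times.} Let $i$ be so large that $p_i\tau_i=1$. Put $\sigma=\sigma_i=\tau_i$ and $I=(t_0-\frac\sigma2,t_0-\frac\sigma4)$. For $j>i$ and $t\in I$, we have $\tau_j=N^{i-j}\sigma$ and $(t-\tau_j,t+\tau_j)\subset(t_0-\sigma,t_0+\sigma)$. Fubini's theorem gives
\[
\frac1{|I|}\int_I\cA_j(t)\,dt\le8\varepsilon_iN^{-(1-\alpha)(j-i)} .
\]
Multiply this by $N^{\zeta(j-i)}$ and sum over $j>i$. Chebyshev's inequality then yields a set $G\subset I$, with $|G|\ge|I|/2$, on which $\cA_j(t)\le C\varepsilon_iN^{-\zeta(j-i)}$ for all $j>i$. Also $\cY_{i+1}(t)\le N^\alpha\varepsilon_i$ for $t\in I$. So for large $i$, induction with \eqref{it} shows
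\begin{equation}\label{dec}
\cY_j(t)+\cA_j(t)\le C\varepsilon_iN^{-\zeta(j-i)},\qquad t\in G,\quad j>i .
\end{equation}

\emph{Step 3. Summation over the pressure levels.} Fix $j>i$, and let $\{t_k\}$ be a maximal $\frac12\tau_j$-separated subset of $G$. It has at most $C\sigma/\tau_j$ points. The intervals $|t-t_k|\le\frac12\tau_j$ cover $G$, and the intervals $|t-t_k|<\tau_j$ have bounded overlap. Since $p_j\tau_j=1$, estimate \eqref{u1} around $t_k$ reads, in the original variables,
\begin{align*}
p_j\int_{|t-t_k|\le\tau_j/2}\int P\one_{\{P\ge p_j\}}\le{}& C\int_{|t-t_k|<\tau_j}\int\frac{p_j}P\one_{\{P>p_j/2\}}(\dv u)^2\\
&+C\tau_j^\alpha\big(\cY_j(t_k)+\cA_j(t_k)\big)^{4/3}.
\end{align*}
We sum over $k$ and $j$. Using \eqref{dec}, the bound $\sum_j\frac{p_j}P\one_{\{P>p_j/2\}}\le4$, and $\frac43\zeta=\frac76(1-\alpha)$, we find
\[
\sum_{j>i}p_j\int_G\int P\one_{\{P\ge p_j\}}\le C\varepsilon_i\sigma^\alpha+C\varepsilon_i^{4/3}\sigma^\alpha\sum_{j>i}N^{-\frac16(1-\alpha)(j-i)}\le C\varepsilon_i\sigma^\alpha .
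\]
On the other hand, we have pointwise
\[
P^2\le Np_i\min\Big\{\frac{P^2}{p_i},P\Big\}+N\sum_{j>i}p_jP\one_{\{P\ge p_j\}},
\]
and the space integral of the first term is at most $N\varepsilon_i\sigma^{\alpha-1}$ for almost every $t\in I$. Hence
\[
\int_G\big(A^2+\|P\|_2^2\big)dt\le C\varepsilon_i\sigma^\alpha.
\]
Since $|G|\ge\sigma/8$, some admissible $s_i\in G$ satisfies $\Phi_{s_i}\le1+C\varepsilon_i\sigma^{\alpha-1}$.
\end{proof}

\section{A priori estimates (II): upper bound of the density}\label{s4}

Let $s$ be an admissible time with $\Phi_s<\infty$, and translate time so that $s=0$. Constants may now also depend on $E_0$ and $m_0$. Set
\[
k\triangleq\frac{3(\gamma-1)}{\gamma-3}=1+\frac{2\gamma}{\gamma-3},\qquad\frac1q\triangleq\frac12-\frac1{4\gamma},\qquad\frac1{q'}\triangleq\frac12+\frac1{4\gamma}.
\]
Let $T_1$ be the smaller of $c_0\Phi_s^{1-k}$ and the remaining time of existence. The constant $c_0\le1$ is fixed below.

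Let $\Lambda$ be large, let $\hat P$ and $H$ be as in \eqref{trunc}, and put
\[
K\triangleq(C_*\Lambda)^{1/\gamma},\qquad\hat\rho\triangleq\min\{\rho,K\}.
\]
Since $\gamma>3$, we can choose integers $n=n(\Lambda)$ such that
\begin{equation}\label{n}
K\Lambda n^{-2}\to0,\qquad n^{3/2}\Lambda^{-1}\to0\qquad\text{as }\Lambda\to\infty .
\end{equation}
Let $\Pi_n$ be the projection onto the Fourier modes in the cube $[-n,n]^3$. By the theorem of M.~Riesz, it is bounded on $L^r$ uniformly in $n$ for $1<r<\infty$.

We define the comparison field by $v=V+W$. Here $W\triangleq\nu^{-1}\nabla\Delta^{-1}\hat P$, so that $\cL W=\nabla\hat P$, and $V=\Pi_nV$ solves
\begin{equation}\label{gal}
\Pi_n(\hat\rho\,\dot v)=\cL V,\qquad V(0)=\Pi_n\big(u(0)-W(0)\big).
\end{equation}
We stress that $\dot v=v_t+u\cdot\nabla v$ is transported by the weak solution. Lemma \ref{lren} gives
\begin{equation}\label{Wt}
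\nu W_t=\nabla\Delta^{-1}\big[-\dv(\hat Pu)+(\hat P-\rho\hat P')\dv u\big],
\end{equation}
so $W\in\mathcal V$.

Problem \eqref{gal} is a linear system of ordinary differential equations for $V$. Its mass matrix is continuous in time. It is also positive definite, because $\hat\rho(t)\not\equiv0$ and a nonzero trigonometric polynomial vanishes only on a null set. The other coefficients belong to $L^2(0,T_1)$. Hence $V$ exists on $[0,T_1]$ and $v\in\mathcal V$.

Let $w=u-v$ and $\cE$ be as in Lemma \ref{lrel}. Put $\Theta(\rho)\triangleq\rho\int_0^\rho\hat P^2(z)z^{-2}dz$, and note that $C^{-1}\hat P^2\le\Theta\le P^2$. We shall estimate
\[
\Phi\triangleq1+a(V,V)+\int\Theta\,dx,\qquad y\triangleq\int\hat\rho|\dot v|^2dx,\qquad X\triangleq\Phi^{3/2}+\|\nabla V\|_3^3+\|\hat P\|_3^3 .
\]
The function $\Phi$ is absolutely continuous, and $\Phi(0)\le C\Phi_s$. For a number $B$ independent of $\Lambda$, we make the bootstrap assumption
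\begin{equation}\label{boot}
\Phi(t)+\int_0^t(y+X)\,dt'\le B\qquad\text{for }0\le t\le T',
\end{equation}
where $T'\le T_1$. Below, $o(1)$ refers to $\Lambda\to\infty$ with $B$ fixed, uniformly in $T'$.

\begin{lemma}\label{lw}
Under \eqref{boot},
\begin{equation}\label{w}
\cE^*\triangleq\esup_{0<t<T'}\cE+\int_0^{T'}\|w\|_{H^1}^2dt=o(1)\,\Lambda^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We first estimate $\cE(0)$. By \eqref{H},
\[
\int H(\rho(0))\,dx\le C\Lambda^{-1}\int P(0)^2\one_{\{P(0)>\Lambda\}}dx=o(1)\Lambda^{-1}.
\]
Next, $w(0)=(1-\Pi_n)(u(0)-W(0))$ and $\|u(0)-W(0)\|_{H^1}^2\le C\Phi_s$. So at time $0$,
\begin{align*}
\int\rho|w|^2dx&\le K\|w\|_2^2+\|\rho\one_{\{\rho>K\}}\|_{3/2}\|w\|_6^2\\
&\le C\Phi_s\big(Kn^{-2}+\Phi_s^{2/3}K^{1-\frac{4\gamma}3}\big)=o(1)\Lambda^{-1},
\end{align*}
by \eqref{n} and $\gamma>3$. Thus $\cE(0)=o(1)\Lambda^{-1}$.

Since $a(W,w)=\int\hat P\dv w\,dx$, inequality \eqref{rel} becomes
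\[
\cE(t)+\int_0^ta(w,w)\,dt'\le\cE(0)+\int_0^t\!\!\int\big[(\cL V-\rho\dot v)\cdot w-(P-\hat P)\dv v\big]dx\,dt'.
\]
Bernstein's inequality and \eqref{n} give
\begin{equation}\label{bern}
\|\nabla V\|_\infty\le Cn^{3/2}\sqrt B=o(1)\Lambda .
\end{equation}
Where $P\ne\hat P$ we have $\hat P\ge\Lambda$. There, for large $\Lambda$,
\[
\dv v=\dv V+\nu^{-1}(\hat P-\langle\hat P\rangle)\ge0,
\]
because $\langle\hat P\rangle\le\gamma E_0$. So the pressure term is nonpositive and can be dropped.

By \eqref{gal},
\[
\cL V-\rho\dot v=-(1-\Pi_n)(\hat\rho\dot v)-(\rho-K)_+\dot v .
\]
We have $\hat\rho=K$ on $\{\rho>K\}$, and $(\rho-K)_+^3\le CK^{3-\gamma}H$ by \eqref{H}. Hence
\[
\Big|\int(\cL V-\rho\dot v)\cdot w\,dx\Big|\le C\sqrt y\,\Big(K^{1/2}n^{-1}+K^{-1/2}(K^{3-\gamma}\cE)^{1/3}\Big)\|w\|_{H^1}.
\]
Using \eqref{poi}, \eqref{boot} and $T'\le1$, we obtain
\[
\cE^*\le C\big(\cE(0)+BKn^{-2}+BK^{1-\frac{2\gamma}3}(\cE^*)^{2/3}\big).
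\]
By Young's inequality, $\cE^*\le C(\cE(0)+BKn^{-2}+B^3K^{3-2\gamma})$. The right side is $o(1)\Lambda^{-1}$, by \eqref{n} and $\gamma>3$.
\end{proof}

\begin{lemma}\label{lphi}
Under \eqref{boot}, and for $\Lambda$ large, we have almost everywhere on $(0,T')$
\begin{equation}\label{phi}
\Phi'+C^{-1}(y+X)\le C\Phi^k+C_B\Lambda\|w\|_{H^1}^2 ,
\end{equation}
where $C$ does not depend on $B$, and neither constant depends on $\Lambda$.
\end{lemma}

\begin{proof}
Test \eqref{gal} with $V_t=\dot v-(W_t+u\cdot\nabla v)$. This gives
\begin{equation}\label{p1}
\frac d{dt}a(V,V)+y\le J\triangleq\int\hat\rho\,|W_t+u\cdot\nabla v|^2dx .
\end{equation}
Next, $\rho\Theta'-\Theta=\hat P^2$ and $\dv u=\nu^{-1}(\hat P-\langle\hat P\rangle)+\dv V+\dv w$. Lemma \ref{lren} and the bound $\hat P^4\le2\Lambda\hat P^3$ therefore yield
\begin{equation}\label{p2}
\frac d{dt}\int\Theta\,dx+\frac1{2\nu}\|\hat P\|_3^3\le C\big(1+\|\nabla V\|_3^3+\Lambda\|\nabla w\|_2^2\big).
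\end{equation}
It remains to estimate $\|\nabla V\|_3^3$ and $J$. We use repeatedly that $\|\hat\rho\|_{2\gamma}\le C\Phi^{1/(2\gamma)}$, which follows from $\hat\rho^\gamma\le C_*\hat P$.

From \eqref{gal} and H\"older's inequality,
\begin{equation}\label{p3}
\|\nabla^2V\|_{q'}\le C\|\hat\rho\dot v\|_{q'}\le C\Phi^{\frac1{4\gamma}}\sqrt y .
\end{equation}
The Gagliardo--Nirenberg inequality gives $\|\nabla V\|_3\le C\|\nabla V\|_2^{1-\theta}\|\nabla^2V\|_{q'}^\theta$ with $\theta=\frac{2\gamma}{4\gamma-3}$. Since $3\gamma<4\gamma-3$, for every $\epsilon>0$ we get
\begin{equation}\label{p4}
\|\nabla V\|_3^3\le C\Phi^{\frac{3\gamma-3}{4\gamma-3}}y^{\frac{3\gamma}{4\gamma-3}}\le\epsilon y+C_\epsilon\Phi^k .
\end{equation}

To estimate $J$, substitute $u=v+w$ in \eqref{Wt} and in $u\cdot\nabla v$. This splits $W_t+u\cdot\nabla v$ into $R_v+R_w$, where
\[
R_f\triangleq f\cdot\nabla v+\nu^{-1}\nabla\Delta^{-1}\big[-\dv(\hat Pf)+(\hat P-\rho\hat P')\dv f\big].
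\]
We have $\|\nabla v\|_3+\|\hat P\|_3\le CX^{1/3}$. The H\"older, Sobolev and Calder\'on--Zygmund inequalities thus give
\[
\|R_f\|_r\le CX^{1/3}\|f\|_{W^{1,r}}\qquad\text{for }r=2\text{ and }r=q .
\]
By \eqref{poi} and \eqref{w}, $\|v\|_{H^1}^2\le C\Phi$, and hence $\|v\|_{W^{1,3}}^3\le CX$. Interpolation shows $\|v\|_{W^{1,q}}^2\le C\Phi^{1-\frac3{2\gamma}}X^{\frac1\gamma}$. Since $\frac23+\frac1\gamma<1$, we obtain
\begin{equation}\label{p5}
\int\hat\rho|R_v|^2dx\le\|\hat\rho\|_{2\gamma}\|R_v\|_q^2\le C\Phi^{1-\frac1\gamma}X^{\frac23+\frac1\gamma}\le\epsilon X+C_\epsilon\Phi^k .
\end{equation}
Finally, \eqref{boot} and \eqref{bern} imply $X\le C_B\Lambda$. As $K\le C\Lambda^{1/3}$,
\begin{equation}\label{p6}
\int\hat\rho|R_w|^2dx\le CKX^{2/3}\|w\|_{H^1}^2\le C_B\Lambda\|w\|_{H^1}^2 .
\end{equation}
Add \eqref{p1} and \eqref{p2}, and insert \eqref{p4}--\eqref{p6} with $\epsilon$ small. Since $\Phi^{3/2}\le\Phi^k$, this gives \eqref{phi}.
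\end{proof}

\begin{proposition}\label{pH1}
There is $c_0\in(0,1]$, depending only on $\mu,\nu,\gamma,E_0,m_0$, such that on $(0,T_1)$
\begin{equation}\label{class}
u\in L^\infty H^1\cap L^3W^{1,3},\qquad P\in L^\infty L^2\cap L^3L^3,\qquad U\in L^2W^{2,q'},
\end{equation}
where $U\triangleq u-\nu^{-1}\nabla\Delta^{-1}P$.
\end{proposition}

\begin{proof}
Under \eqref{boot}, Lemmas \ref{lw} and \ref{lphi} give
\[
\Phi(t)+\int_0^t(y+X)\,dt'\le C_2(\Phi_s+B^kT_1)+o(1),
\]
where $C_2\ge1$ is independent of $B$ and satisfies $\Phi(0)\le C_2\Phi_s$. Choose $B=4C_2\Phi_s$ and $c_0=(4C_2)^{-k}$. The right side is then at most $B/2+o(1)$. By continuity, \eqref{boot} holds with $T'=T_1$ for all large $\Lambda$.

Let $\Lambda\to\infty$. Then $\hat P\to P$ pointwise, and $v\to u$ in $L^2H^1$ by \eqref{w}. Hence $V\to U$ in the sense of distributions. Now \eqref{class} follows from \eqref{boot}, \eqref{p3} and lower semicontinuity.
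\end{proof}

We can now bound the density.

\begin{proposition}\label{prho}
On every compact interval $I\subset(0,T_1)$, properties \eqref{reg} and \eqref{low} hold, and \eqref{en} is an equality.
\end{proposition}

\begin{proof}
\emph{Step 1. A transport identity.} Set
\[
\psi\triangleq\Delta^{-1}\dv(\rho u),\qquad\cC\triangleq u\cdot\nabla\psi-\Delta^{-1}\dv\dv(\rho u\otimes u),\qquad Z\triangleq\rho e^{\psi/\nu}.
\]
By \eqref{class}, $\rho u\in L^\infty L^r$ with $\frac1r=\frac1{2\gamma}+\frac16<\frac13$. So $\psi$ is bounded, $Z$ is comparable to $\rho$, and $\cC\in L^\infty L^2$.

Applying $\Delta^{-1}\dv$ to the momentum equation gives $\dot\psi=F+\langle P\rangle+\cC$. In particular $\psi\in H^1_{t,x}$, and
\[
Z_t+\dv(Zu)=\nu^{-1}Z\dot\psi .
\]
Apply Lemma \ref{lren} to this equation, multiply by $e^{-\psi/\nu}$, and integrate. Since $\dot\psi-\nu\dv u=\langle P\rangle+\cC-P$, we obtain
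\begin{equation}\label{Z}
\nu\frac d{dt}\int e^{-\psi/\nu}g(Z)\,dx=\int e^{-\psi/\nu}\big(Zg'(Z)-g(Z)\big)\big(\langle P\rangle+\cC-P\big)dx
\end{equation}
for every $g\in C^1([0,\infty))$ with bounded derivative.

\emph{Step 2. All moments of the density.} Consider the statement
\[
(\mathrm M_m):\qquad\rho\in L^\infty(t',T_1;L^m)\cap L^{m+\gamma}((t',T_1)\times\T^3)\quad\text{for all }t'\in(0,T_1).
\]
It holds for $m=2\gamma$, by \eqref{class}. We claim that $(\mathrm M_m)$ implies $(\mathrm M_{m+d})$, where $d=\frac{\gamma-3}6$.

Put $l=m+\frac\gamma3$ and $r=l/(l-m-d)$. Since $d+1<\frac\gamma3$, we have $1<r<l$. The space $W^{1,3}$ embeds in every $L^p$ with $p<\infty$, so $\|\cC\|_r\le C\|u\|_{W^{1,3}}^2\|\rho\|_l$. It follows that
\[
\int\rho^{m+d}|\cC|\,dx\le C\|u\|_{W^{1,3}}^2\|\rho\|_l^{m+d+1}\le C\|u\|_{W^{1,3}}^2\Big(1+\|\rho\|_m^{\frac{2m}3}\|\rho\|_{m+\gamma}^{\frac{m+\gamma}3}\Big).
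\]
The right side is a product of functions in $L^{3/2}(t',T_1)$ and $L^3(t',T_1)$, so it is integrable.

In \eqref{Z}, take $g(z)=z^{m+d}$ for $z\le R$, continued by its tangent line for $z>R$. Then $zg'-g=(m+d-1)\min\{z,R\}^{m+d}$. Integrate from an arbitrarily small positive time at which $\rho\in L^{m+\gamma}$, and let $R\to\infty$. Monotone convergence gives $(\mathrm M_{m+d})$. By induction,
\[
\rho\in L^\infty(t',T_1;L^m)\qquad\text{for all }m<\infty\text{ and }t'>0 .
\]

\emph{Step 3. Upper and lower bounds.} We have $\frac1{q'}-\frac13<\frac14$. So \eqref{class} and Step 2 give $u\in L^2(t',T_1;W^{1,4})$, and $W^{1,4}\subset C^{1/4}$. The function $\cC$ is the commutator $\sum_{i,j}[u_i,\partial_i\partial_j\Delta^{-1}](\rho u_j)$. Hence
\[
|\cC(x)|\le C\int\frac{|u(x)-u(x')|}{|x-x'|^3}\,\rho|u|(x')\,dx'\le C\|u\|_{W^{1,4}}^2\|\rho\|_{13}.
\]
Therefore $h\triangleq\nu^{-1}(\langle P\rangle+\|\cC\|_\infty)\in L^1(t',T_1)$.

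By Step 2 we may take $g(z)=z^{m+1}$ in \eqref{Z}. Let $N_m=(m_0^{-1}\int\rho Z^mdx)^{1/m}$. Since $P\ge cZ^\gamma$, Jensen's inequality for the measure $\rho\,dx/m_0$ gives
\[
N_m'\le hN_m-cN_m^{1+\gamma},
\]
with $c>0$ independent of $m$. Thus $N_m(t)\le C(t-t')^{-1/\gamma}$ uniformly in $m$. Letting $m\to\infty$ shows that $\rho$ is bounded on $I\times\T^3$.

Next take $g(z)=(\epsilon+z)^{-m}$, for which $|zg'-g|\le(m+1)g$. Now $\langle P\rangle+\cC-P\in L^1(I;L^\infty)$, so Gronwall's inequality gives
\[
\|(\epsilon+Z(t))^{-1}\|_m\le C_I\|(\epsilon+Z(t'))^{-1}\|_m\qquad\text{for }t'<t\text{ in }I,
\]
with $C_I$ independent of $m\ge1$ and $\epsilon$. Letting $m\to\infty$ and then $\epsilon\to0$ proves \eqref{low}.

\emph{Step 4. The flux and the energy.} For large $\Lambda$ we have $\hat\rho=\rho$ on $I$. By \eqref{boot}, $\rho\dot v$ is then bounded in $L^2(I\times\T^3)$. By \eqref{gal}, it converges weakly to $\cL U$. Hence $U\in L^2(I;H^2)$. Since $\nu\dv U=F+\langle P\rangle$ and $\curl U=\omega$, this proves \eqref{reg}.

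Finally, use \eqref{w} to pass to the limit in $\frac d{dt}\int\frac12\rho|v|^2dx=\int\rho\dot v\cdot v\,dx$. This yields
\[
\frac d{dt}\int\frac12\rho|u|^2dx=\int\cL U\cdot u\,dx=-a(u,u)+\int P\dv u\,dx .
\]
Because $\rho$ is bounded, Lemma \ref{lren} gives $\frac d{dt}\int\frac P{\gamma-1}dx=-\int P\dv u\,dx$. Adding the two identities gives equality in \eqref{en}.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}\label{s5}

\subsection{Proof of Theorem \ref{th2}}

Almost every time is admissible, and $k-1=\frac{2\gamma}{\gamma-3}$. So the first assertion follows from Propositions \ref{pH1} and \ref{prho}. If $t_*\in\cS$, it implies $t_*-s\ge c_0\Phi_s^{-2\gamma/(\gamma-3)}$ for almost every $s<t_*$ with $\Phi_s<\infty$. This is the second assertion. \hfill$\Box$

\subsection{Proof of Theorem \ref{th1}}

The set of regular times is open by definition, so $\cS$ is closed.

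Let $t_0$ satisfy \eqref{crit}, and take $\sigma_i$ and $s_i$ from Proposition \ref{pgood}. Since $\frac{2\gamma}{\gamma-3}=\frac1{1-\alpha}$, we have for large $i$
\[
c_0\Phi_{s_i}^{-\frac{2\gamma}{\gamma-3}}=c_0\,\sigma_i\big(\sigma_i^{1-\alpha}\Phi_{s_i}\big)^{-\frac1{1-\alpha}}>\sigma_i>t_0-s_i>0 .
\]
The time $s_i$ is admissible, so Propositions \ref{pH1} and \ref{prho} show that $t_0$ is regular.

For $f\in L^1(\mathbb R)$ and $\alpha<1$, the set of points $t$ at which
\[
\limsup_{\tau\to0}\tau^{-\alpha}\int_{t-\tau}^{t+\tau}|f|\,dt'>0
\]
has zero $\mathcal H^\alpha$ measure \cite[Section 2.4.3]{EG}. Applied to $f=\|\nabla u\|_2^2$, this gives \eqref{haus}.

Finally, let $t$ be a regular time. Then $\Phi_s$ is essentially bounded near $t$. So $t$ lies in the interval $(s,s+T_1)$ attached to some admissible $s<t$. By Proposition \ref{prho}, \eqref{reg}, \eqref{low} and the energy equality hold in a neighborhood of $t$. A finite covering extends them to any compact interval of regular times. \hfill$\Box$

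\end{document}
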